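\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\df}{\operatorname{def}}
\numberwithin{equation}{section}

\title{Separated variable equations for rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G30, 14H30; Secondary 11D41, 12E05, 05C25}
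\keywords{Separated variables, fiber product, Ritt's second theorem, Euclidean orbifold, uniform boundedness}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be rational functions with $\deg A\le\deg B$, and suppose that the curve $A(x)=B(y)$ has a component of genus $0$ or $1$. We prove that, after a common left factor is cancelled, $A$ is ramified like a power map, a Chebyshev polynomial or a Latt\`es map at all but an absolutely bounded number of points. Neither irreducibility of the curve nor indecomposability of the functions is assumed. This extends the theorems of Ritt and of Bilu and Tichy to rational functions, up to a bounded error. We deduce that all but finitely many solutions of $A(x)=B(y)$ in a number field $K$ lie on a number of curves bounded in terms of $[K:\bbQ]$ alone.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $k$ be an algebraically closed field of characteristic $0$, and let $A,B\in k(z)$ be nonconstant rational functions. The {\bf separated variable curve} attached to $A$ and $B$ is
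\[
C_{A,B}:=\{(x,y)\in\bbP^1\times\bbP^1 : A(x)=B(y)\}.
\]
By a {\bf component} we mean an irreducible component over $k$. For a component $Z$, we write $g(Z)$ for its geometric genus, and $d_x(Z)$ and $d_y(Z)$ for the degrees of its projections to the $x$-line and the $y$-line.

Several classical equations are governed by the components of genus at most $1$. By Faltings' theorem, they contain all but finitely many solutions of $A(x)=B(y)$ in any given number field. By the theorems of L\"uroth and Picard, they contain all solutions of $A\circ U=B\circ V$ in nonconstant rational functions, or in nonconstant meromorphic functions on $\bbC$. This leads to the following problem, which goes back to Ritt \cite{ritt} and Fried \cite{fried}.

\begin{prob}\label{prob:main}
Describe the pairs of rational functions $(A,B)$ for which $C_{A,B}$ has a component of genus $0$ or $1$.
\end{prob}

\subsection{Polynomials and irreducible curves}

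Much is known when $A$ and $B$ are polynomials. Ritt's second theorem \cite{ritt} describes the polynomial solutions of $A\circ U=B\circ V$ in terms of power maps and Chebyshev polynomials. Bilu and Tichy \cite{BT} showed that if $A(x)=B(y)$ has infinitely many integer solutions, then cancelling a common left factor leaves a pair of one of five standard kinds. Avanzi and Zannier \cite{AZ} treated rational solutions when $A=B$. The companion problem of Davenport, Lewis and Schinzel, which asks when $A(x)-B(y)$ is reducible, is the subject of recent work of Behajaina, K\"onig and Neftin \cite{BKN}.

For rational functions, the known results require extra hypotheses. If $C_{A,B}$ is irreducible, then its genus is determined by the ramification of $A$ and $B$ \cite{fried}. In this case Pakovich \cite{pak18} showed that genus at most $1$ forces $\deg B\le 84\deg A$, unless the Galois closure of $A$ has genus at most $1$. His bounds for components of reducible curves \cite{pak23,pakLB} assume that certain fiber powers of $A$ have no nontrivial components of small genus. Neftin and Zieve \cite{NZ} study indecomposable maps of large degree using the classification of finite simple groups. The principle that a small genus forces almost uniform ramification appears in their work and in unpublished work of Do and Zieve.

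The obstacle in general is that the genus of a single component is not determined by the ramification of $A$ and $B$. It depends on the monodromy group, and there is no classification of the monodromy groups of decomposable rational functions.

\subsection{Components of small genus}

In this article we solve Problem~\ref{prob:main} up to a bounded error, in a sense made precise by the next definition. We write $\deg_xA$ for the local degree of $A$ at $x$.

\begin{defn}
A {\bf Euclidean signature} is a function $\nu:\bbP^1(k)\to\{1,2,\ldots\}\cup\{\infty\}$ such that $\sum_p(1-1/\nu(p))=2$. Its values different from $1$ form one of the lists
\[
(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).
\]
A point $x$ is {\bf $\nu$-irregular} for $A$ if $\deg_xA\ne\nu(A(x))$. In particular, every $x$ with $\nu(A(x))=\infty$ is irregular. The {\bf defect} $\df(A)$ is the minimum over $\nu$ of the number of $\nu$-irregular points. We call $A$ {\bf $\nu$-Euclidean} if $\deg_xA$ divides $\nu(A(x))$ whenever the latter is finite.
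\end{defn}

Power maps, Chebyshev polynomials and Latt\`es maps are Euclidean, and they have defect at most $4$. A function of defect $c$ has at most $c+4$ critical values, whereas a general function of degree $n$ has $2n-2$.

\begin{thm}\label{thm:main}
There is an absolute constant $c$ with the following property. Suppose that $\deg A\le\deg B$ and that $Z$ is a component of $C_{A,B}$ of genus at most $1$. Then there are decompositions $A=\varphi\circ A_0$ and $B=\varphi\circ B_0$ with $Z\subseteq C_{A_0,B_0}$, and a Euclidean signature $\nu$ for which $A_0$ has at most $c$ irregular points.

If moreover $d_x(Z)>c$ and $d_y(Z)>c$, then one of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item $A_0$ is $\nu$-Euclidean, and $\deg_yB_0$ is a multiple of $\nu(B_0(y))$ for all but at most four of the points $y$ with $\nu(B_0(y))<\infty$.
\item $\deg B_0\le24\deg A_0$, and $B_0$ has at most $c$ irregular points for the same $\nu$.
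\end{enumerate}
\end{thm}

\begin{ex}
Both alternatives occur in arbitrarily large degree. Ritt's rational curves $x^n=y^rv(y)^n$, with $\gcd(r,n)=1$, are of type (a). For type (b), take $A=B=z^a(1-z)^b$ with $a,b\ge1$ coprime. This polynomial has defect at most $4$, and it is not Euclidean when $a+b$ is large. The curve $C_{A,A}$ has a rational component with $d_x=d_y=a+b-1$, parametrized by
\[
y=\frac{s^a-1}{s^{a+b}-1},\qquad x=s^by.
\]
\end{ex}

The proof allows the genus to grow linearly with the degree, and it applies to many components at once. Define the {\bf genus ratio} of a component by
\[
r(Z):=\frac{2g(Z)-2}{\max\{d_x(Z),d_y(Z)\}}.
\]
Let $\calZ$ be a nonempty set of components of $C_{A,B}$. We say that $(A,B)$ is {\bf minimal} for $\calZ$ if one cannot write $A=\varphi\circ A'$ and $B=\varphi\circ B'$ with $\deg\varphi\ge2$ so that $C_{A',B'}$ contains every member of $\calZ$. In these terms the result has a converse.

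\begin{thm}\label{thm:ratio}
For every $\rho\ge0$ there is a constant $c(\rho)$ such that the following hold.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\deg A\le\deg B$, and $(A,B)$ is minimal for a nonempty set of components of genus ratio at most $\rho$, then $\df(A)\le c(\rho)$.
\item Conversely, for every $A$, all components of $C_{A,A}$ have genus ratio at most $2\df(A)-4$.
\end{enumerate}
\end{thm}

The pair $(A,A)$ is minimal for the set of all components of $C_{A,A}$. Thus Theorem~\ref{thm:ratio} characterizes the functions of bounded defect. It also gives a counterpart for rational functions of the theorem of Avanzi and Zannier.

\begin{cor}\label{cor:AA}
Every nonconstant $A\in\bbC(z)$ can be written as $\varphi\circ A_0$ with $\df(A_0)\le c(0)$ in such a way that, for all nonconstant meromorphic functions $U,V$ on $\bbC$,
\[
A\circ U=A\circ V\quad\Longleftrightarrow\quad A_0\circ U=A_0\circ V.
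\]
\end{cor}

\subsection{Solutions in number fields}

Over $k$ there can be arbitrarily many components of genus $0$, as the curve $x^n=y^n$ shows. Few of those lines are defined over a given number field. Our last result says that the same is true for every separated variable equation.

\begin{thm}\label{thm:uniform}
For every $d\ge1$ there is a constant $N(d)$ with the following property. Let $K$ be a number field, let $A,B\in K(z)$ be nonconstant with $\deg A\le\deg B$, and suppose that the set
\[
S:=\{P\in C_{A,B}(\Kbar):[K(P):\bbQ]\le d\}
\]
is infinite. Then:
\begin{enumerate}[label=\rm(\alph*)]
\item There are decompositions $A=\varphi\circ A_0$ and $B=\varphi\circ B_0$ over $K$ such that $\df(A_0)\le N(d)$ and all but finitely many points of $S$ lie on $C_{A_0,B_0}$.
\item At most $N(d)$ components of $C_{A,B}$ contain infinitely many points of $S$.
\end{enumerate}
\end{thm}

The bound does not depend on the degrees of $A$ and $B$. Part (b) uses Merel's theorem on torsion of elliptic curves, and it also contains that theorem; see Remark~\ref{rem:merel}.

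\subsection{Scope and method}

We do not give an explicit list of pairs, as Bilu and Tichy do. Functions of bounded degree have bounded defect, so the sporadic cases are absorbed into the constants, which are effective but large. The conditions in Theorem~\ref{thm:main} are necessary, and we do not claim that they suffice for genus at most $1$.

As is usual in the study of monodromy groups of genus zero \cite{GT}, we express the Riemann--Hurwitz formula through fixed points of inertia elements. The components define a vertex-transitive graph on the generic fiber of $A$. A small genus ratio means that the fixed sets of inertia elements have small boundary in this graph, and such sets are very restricted. The classification of finite simple groups is not used.

\subsection*{Outline of the paper}

Section~\ref{sec:curves} sets up the monodromy description of $C_{A,B}$ and proves Theorem~\ref{thm:ratio}(b). Section~\ref{sec:tools} states the results we quote and proves three general lemmas. We prove Theorem~\ref{thm:ratio}(a) in Section~\ref{sec:defect} and Theorem~\ref{thm:main} in Section~\ref{sec:other}. Section~\ref{sec:arith} deals with fields of definition and contains the proof of Theorem~\ref{thm:uniform}.

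\section{Separated variable curves}\label{sec:curves}

From now on we put $n:=\deg A$ and $m:=\deg B$, and we assume $n\le m$.

\subsection{Monodromy}

Let $t$ be transcendental over $k$. Let $\Omega_A$ and $\Omega_B$ be the sets of roots of $A(x)=t$ and $B(y)=t$, regarded as disjoint. Let $G$ be the Galois group over $k(t)$ of the field generated by all these roots. It acts transitively on $\Omega_A$ and on $\Omega_B$. For each $p\in\bbP^1(k)$, fix a generator $\gamma_p$ of an inertia group above $p$. All but finitely many $\gamma_p$ are trivial.

Every transitive $G$-set corresponds to a cover of the $t$-line. The points above $p$ correspond to the cycles of $\gamma_p$, and their local degrees are the cycle lengths. The components of $C_{A,B}$ correspond to the orbits of $G$ on $\Omega_A\times\Omega_B$. We use the same letter for a component and its orbit, so that
\[
d_x(Z)=|Z|/n\ \ge\ d_y(Z)=|Z|/m.
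\]
Equivalently, the components correspond to the orbits on $\Omega_A$ of the stabilizer of a point of $\Omega_B$.

\subsection{Minimal pairs}

\begin{lem}\label{lem:minimal}
Let $\calZ$ be a nonempty set of components of $C_{A,B}$.
\begin{enumerate}[label=\rm(\alph*)]
\item There are decompositions $A=\varphi\circ A_0$ and $B=\varphi\circ B_0$ such that $C_{A_0,B_0}$ contains every member of $\calZ$ and $(A_0,B_0)$ is minimal for $\calZ$. If $k=\Kbar$, $A,B\in K(z)$, and $\calZ$ is stable under $\Gal(\Kbar/K)$, then we may take $\varphi,A_0,B_0\in K(z)$.
\item If $(A,B)$ is minimal for $\calZ$, then the bipartite graph on $\Omega_A\sqcup\Omega_B$ with edge set $\bigcup_{Z\in\calZ}Z$ is connected.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be the ring of pairs $(a,b)\in k(x)\times k(y)$ such that $a(x)=b(y)$ on every $Z\in\calZ$. Each component dominates both lines, so $F$ is a field and embeds in $k(x)$. By L\"uroth's theorem it is generated over $k$ by one pair $(A_0,B_0)$. Since $(A,B)\in F$, we obtain $\varphi$. Any further decomposition would produce a pair that lies in $F$, so $(A_0,B_0)$ is minimal.

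In the Galois-stable case, the image of $F$ in $\Kbar(x)$ descends to a subfield of $K(x)$, so we may take $A_0\in K(x)$. Then $B_0$ and $\varphi$ are determined by $A_0$, and hence are Galois-invariant. This proves (a).

For (b), the set $\Pi$ of connected components of the graph is a $G$-set. It receives equivariant surjections from $\Omega_A$ and $\Omega_B$, and these agree on each $Z\in\calZ$. The corresponding cover of the $t$-line is dominated by $\bbP^1$, so it is given by a rational function $\varphi$ of degree $|\Pi|$. Minimality gives $|\Pi|=1$.
\end{proof}

\subsection{Euclidean signatures}

Let $\nu$ be a Euclidean signature, and let $h:W\to\bbP^1$ be a nonconstant map from a smooth projective curve. With the convention $1/\infty=0$, the Riemann--Hurwitz formula can be written as
\begin{equation}\label{eq:orbifold}
2g(W)-2=\sum_{w\in W}\left(\frac{\deg_wh}{\nu(h(w))}-1\right).
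\end{equation}
Indeed, the fiber over $p$ contributes $(\deg h-|h^{-1}(p)|)-(1-1/\nu(p))\deg h$.

\begin{lem}\label{lem:irregular}
Suppose that $A$ has exactly $i$ irregular points for $\nu$, and let $I$ be the set of those irregular $x$ with $\nu(A(x))<\infty$. Let $c\ge i$.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $\sum_{x\in I}\deg_xA/\nu(A(x))=i-2$. In particular, $\sum_{x\in I}\deg_xA\le6c$.
\item If $n>12c$, then $\nu$ is the only Euclidean signature for which $A$ has at most $c$ irregular points.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is \eqref{eq:orbifold} for $h=A$, together with the fact that the finite values of $\nu$ are at most $6$. For (b), let $\nu'$ be another such signature. If $\nu(p)<\infty$, then by (a) there are at least $(n-6c)/6>c$ points of local degree $\nu(p)$ above $p$. One of them is not $\nu'$-irregular, so $\nu'(p)=\nu(p)$. By symmetry, $\nu'=\nu$.
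\end{proof}

Using the signature with $\nu(0)=\nu(\infty)=\infty$, we also have the trivial bound
\begin{equation}\label{eq:trivial}
\df(A)\le4n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}\textup{(b)}]
Choose $\nu$ realizing the defect, and let $I$ be as in Lemma~\ref{lem:irregular}. Let $W$ be the normalization of a component of $C_{A,A}$, let $e$ be the common degree of its two projections, and let $h=A(x)=A(y)$ on $W$. At a point above $(x,y)$, the local degree of $h$ is the least common multiple of $\deg_xA$ and $\deg_yA$. So a term of \eqref{eq:orbifold} can be positive only if $x\in I$ or $y\in I$. The local degrees of $h$ at the points above a given $x$ add up to $e\deg_xA$, and likewise for $y$. Hence $2g(W)-2\le2e(\df(A)-2)$ by Lemma~\ref{lem:irregular}(a).
\end{proof}

\section{Tools for curves and graphs}\label{sec:tools}

\subsection{Background}

We quote three results on curves. The first is Frey's consequence of Faltings' theorem on subvarieties of abelian varieties, and the second is a case of the Castelnuovo--Severi inequality.

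\begin{thm}[{\cite{faltings,frey}}]\label{thm:frey}
If a geometrically irreducible curve over a number field $K$ has infinitely many points of degree at most $d$ over $K$, then over $\Kbar$ it carries a nonconstant function of degree at most $2d$.
\end{thm}

\begin{thm}[{\cite[Corollary 3.11.4]{stich}}]\label{thm:CS}
If the function field of a curve over $k$ is generated by two nonconstant functions of degrees $d_1$ and $d_2$, then the genus is at most $(d_1-1)(d_2-1)$.
\end{thm}

\begin{thm}[{\cite{merel}}]\label{thm:merel}
The order of a rational torsion point on an elliptic curve over a number field of degree at most $d$ is bounded in terms of $d$.
\end{thm}

We also quote two results on graphs. All graphs are finite and simple.

\begin{thm}[{Mader \cite{mader}; see \cite[Lemma 3.3.3]{GR}}]\label{thm:mader}
In a connected vertex-transitive graph of degree $D$, at least $D$ edges leave every nonempty proper set of vertices.
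\end{thm}

Call a graph {\bf $s$-ring-like} if its vertices can be partitioned into blocks of size at most $s$, and the blocks arranged in a cycle, so that every automorphism of the graph permutes the blocks by a rotation or reflection of that cycle.

\begin{thm}[DeVos--Mohar \cite{DM}]\label{thm:DM}
Let $\Gamma$ be a connected vertex-transitive graph of diameter at least $31(s+1)^2$. Let $F$ be a set of at most half of the vertices which induces a connected subgraph. Suppose that at most $s$ vertices outside $F$ have a neighbor in $F$. Then either $|F|\le2s^3+s^2$, or $\Gamma$ is $s$-ring-like.
\end{thm}

\subsection{General lemmas}

Throughout, $\Pr$ denotes probability with respect to a uniformly random element $g\in G$. For $F\subseteq\Omega_A\sqcup\Omega_B$ and points $u,v$ of $\Omega_A\sqcup\Omega_B$, set
\[
\delta_F(u,v):=n\cdot\Pr(\text{exactly one of $gu$ and $gv$ lies in $F$}).
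\]
This is a $G$-invariant pseudometric, and it does not change when $F$ is replaced by its complement. For $\sigma\in G$, let $\delta_\sigma$ be the pseudometric attached to the fixed set of $\sigma$. Then $\delta_\sigma(u,v)=n\epsilon_\sigma(u,v)+n\epsilon_\sigma(v,u)$, where
\[
\epsilon_\sigma(u,v):=\Pr(\sigma\text{ fixes $gu$ and moves $gv$}).
\]

\subsubsection{The genus of a component}

\begin{lem}\label{lem:budget}
Let $Z$ be a component and let $(u,v)\in Z$. For each $p$ choose $j_p\in\{1,\ldots,6\}$, and put $\sigma_p=\gamma_p^{j_p}$. Then
\begin{equation}\label{eq:onesided}
\sum_p\epsilon_{\sigma_p}(u,v)\le12\left(\frac{2g(Z)-2}{|Z|}+\frac2n\right),\qquad
\sum_p\epsilon_{\sigma_p}(v,u)\le12\left(\frac{2g(Z)-2}{|Z|}+\frac2m\right).
\end{equation}
In particular, if $r(Z)\le\rho$, then
\begin{equation}\label{eq:budget}
\sum_p\delta_{\sigma_p}(u,v)\le R:=24\rho+48.
\end{equation}
\end{lem}

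\begin{proof}
Let $I_p=\langle\gamma_p\rangle$. The number of orbits of $I_p$ on a finite set is the average number of fixed points of its elements. So for a transitive $G$-set $\Omega$ with associated curve $W$, and any $\omega\in\Omega$, the Riemann--Hurwitz formula reads
\[
\frac{2g(W)-2}{|\Omega|}=-2+\sum_p\frac1{|I_p|}\sum_{\tau\in I_p}\Pr(\tau\text{ moves }g\omega).
\]
Subtracting the formula for $\Omega_A$ from the formula for $Z$ gives
\[
\frac{2g(Z)-2}{|Z|}+\frac2n=\sum_p\frac1{|I_p|}\sum_{\tau\in I_p}\epsilon_\tau(u,v).
\]
If $\sigma_p$ fixes $gu$ and moves $gv$, then so do at least half of the elements of $\langle\sigma_p\rangle$. This subgroup has index at most $6$ in $I_p$. Hence the term indexed by $p$ is at least $\epsilon_{\sigma_p}(u,v)/12$, which proves the first inequality in \eqref{eq:onesided}. The second is proved in the same way. Adding the two and multiplying by $n$ gives \eqref{eq:budget}, because $n(2g(Z)-2)/|Z|=r(Z)$ and $n\le m$.
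\end{proof}

\subsubsection{Sets with small boundary}

The degree of the graph in the next lemma is arbitrary, so the hypothesis does not by itself bound the number of boundary edges.

\begin{lem}\label{lem:isoperimetry}
For each integer $L\ge1$ there is an integer $M=M(L)\ge1$ with the following property. Let $\Gamma$ be a connected $G$-invariant graph on $\Omega_A$, and let $F\subseteq\Omega_A$ satisfy $\delta_F(u,u')\le L$ for every edge $\{u,u'\}$. Then either $\min\{|F|,n-|F|\}\le M$, or $\Gamma$ is $M$-ring-like.
\end{lem}

\begin{proof}
We may assume that $f:=|F|$ satisfies $2L\le f\le n/2$. Fix a vertex $u$. For any vertex $u'$ we have
\[
f-\tfrac12\delta_F(u,u')=n\Pr(gu\in F\text{ and }gu'\in F)\ge0,
\]
and the sum of these numbers over all $u'\in\Omega_A$ is $f^2$. Let $\ell=\lfloor f/(2L)\rfloor$, so that $\ell\ge f/(4L)$, and let $X$ be the ball of radius $\ell$ about $u$ in $\Gamma$. The triangle inequality gives $\delta_F(u,u')\le f/2$ for $u'\in X$. Therefore
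\[
|X|\le4f/3<n.
\]

Let $D$ be the degree of $\Gamma$. Since $\Gamma$ is connected and $X\ne\Omega_A$, there is a geodesic $u=u_0,u_1,\ldots,u_\ell$. The closed neighborhoods of the vertices $u_{3i}$ with $3i<\ell$ are disjoint and lie in $X$. Thus $(D+1)\ell/3\le4f/3$, and so $D<16L$.

Choose an ordered edge $(u,u')$ uniformly at random and translate it by $g$. The result is again a uniformly random ordered edge. Hence the proportion of edges leaving $F$ is at most $L/n$, and their number is at most $DL/2\le s:=8L^2$. Every connected component of the subgraph induced on $F$ meets one of these edges. So some component $F_0$ has at least $f/s$ vertices, and at most $s$ vertices outside $F_0$ have a neighbor in $F_0$.

If $f$ is large in terms of $L$, then $|F_0|>2s^3+s^2$. The diameter of $\Gamma$ is then also at least $31(s+1)^2$, because $D<16L$ and $n\ge2f$. Now apply Theorem~\ref{thm:DM}.
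\end{proof}

\subsubsection{Recognizing a Euclidean signature}

\begin{lem}\label{lem:euler}
Suppose that $A$ has at most $M$ critical values. Suppose also that for every $p$ and every $j\in\{1,\ldots,6\}$, the element $\gamma_p^j$ either fixes at most $M$ points of $\Omega_A$ or moves at most $M$ points of $\Omega_A$. Then $\df(A)\le240(6M^2+2)$.
\end{lem}

\begin{proof}
By \eqref{eq:trivial} we may assume $n>60(6M^2+2)$. Let $\nu(p)$ be the least $j\in\{1,\ldots,6\}$ such that $\gamma_p^j$ moves at most $M$ points of $\Omega_A$, and put $\nu(p)=\infty$ if there is no such $j$. Then $\nu(p)=1$ unless $p$ is a critical value. Write $n_p=|A^{-1}(p)|$.

Suppose that $\nu(p)<\infty$. A point whose $\gamma_p$-cycle has length different from $\nu(p)$ is either moved by $\gamma_p^{\nu(p)}$ or fixed by $\gamma_p^j$ for some $1\le j<\nu(p)$. There are at most $6M$ such points, so
\[
|n_p-n/\nu(p)|\le6M.
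\]
If $\nu(p)=\infty$, then at most $6M$ points lie in cycles of length at most $6$, so $n_p\le n/7+6M$.

Put $\chi=\sum_p(1-1/\nu(p))-2$, which is an integer multiple of $1/60$. Let $q$ be the number of points with $\nu(p)=\infty$. Since $\sum_p(n-n_p)=2n-2$, we have
\begin{equation}\label{eq:chi}
n\chi=\sum_p\left(n_p-\frac n{\nu(p)}\right)-2,
\end{equation}
and only critical values contribute to this sum. It follows that
\[
-6M^2-2\le n\chi\le qn/7+6M^2.
\]
The first inequality gives $\chi\ge0$. Suppose that $\chi>0$. If $q=0$, then $\chi\ge1/60$. If $q=1$, $q=2$ or $q\ge3$, then $\chi$ is at least $1/6$, $1/2$ or $q-2$ respectively, and so $\chi\ge q/6$. In every case $\chi-q/7\ge1/60$, which contradicts the second inequality.

Thus $\chi=0$, and $\nu$ is a Euclidean signature. At most $6M^2$ irregular points lie above points where $\nu$ is finite. By \eqref{eq:chi}, at most $6M^2+2$ points lie above those where $\nu$ is infinite.
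\end{proof}

\section{Minimal pairs have bounded defect}\label{sec:defect}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}\textup{(a)}]
Let $\calZ$ be the given set of components. Define a graph $\Gamma$ on $\Omega_A$ by joining distinct points that have a common neighbor in the bipartite graph of Lemma~\ref{lem:minimal}(b). Then $\Gamma$ is connected and $G$-invariant. By \eqref{eq:budget} and the triangle inequality,
\begin{equation}\label{eq:edge}
\sum_p\delta_{\gamma_p^{j_p}}(u,u')\le2R
\end{equation}
for every edge $\{u,u'\}$ and every choice of $j_p\in\{1,\ldots,6\}$. Let $L=\lceil2R\rceil$, and let $M=M(L)$ be as in Lemma~\ref{lem:isoperimetry}. By \eqref{eq:trivial} we may assume $n>5M$.

Suppose first that $\Gamma$ is $M$-ring-like. The blocks give a decomposition $A=A_1\circ A_2$ with $\deg A_2\le M$ and $\ell:=\deg A_1>5$. The monodromy group of $A_1$ acts by symmetries of an $\ell$-cycle, so each of its nontrivial elements has at most two fixed points. Each critical value of $A_1$ therefore contributes at least $(\ell-2)/2$ to the total ramification $2\ell-2$, and there are at most eight critical values. Lemma~\ref{lem:euler} bounds $\df(A_1)$ by an absolute constant. For any signature, an irregular point of $A$ is either a critical point of $A_2$ or a preimage of an irregular point of $A_1$. Hence $\df(A)\le M\df(A_1)+2M$.

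Now suppose that $\Gamma$ is not $M$-ring-like. By \eqref{eq:edge} and Lemma~\ref{lem:isoperimetry}, each $\gamma_p^j$ with $1\le j\le6$ either fixes at most $M$ points of $\Omega_A$ or moves at most $M$ of them. In view of Lemma~\ref{lem:euler}, it remains to bound the number of critical values of $A$.

If $\gamma_p$ fixes at most $M$ points, then $p$ contributes at least $(n-M)/2>2n/5$ to the total ramification $2n-2$. So there are at most four such $p$.

For every other critical value $p$, the set $F_p\subseteq\Omega_A$ moved by $\gamma_p$ has between $1$ and $M$ elements. Fix a subtree $\mathcal T$ of $\Gamma$ with $M+1$ vertices, and a vertex $u_0$ of $\mathcal T$. No translate of $\mathcal T$ is contained in $F_p$. So whenever $gu_0\in F_p$, some edge of $g\mathcal T$ has exactly one end in $F_p$. Consequently
\[
\sum_{\{u,u'\}\text{ edge of }\mathcal T}\delta_{\gamma_p}(u,u')\ \ge\ n\Pr(gu_0\in F_p)=|F_p|\ge1.
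\]
Summing over $p$ and applying \eqref{eq:edge} to each of the $M$ edges of $\mathcal T$, we see that there are at most $2RM$ such critical values.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AA}]
Let $\calZ$ be the set of components of $C_{A,A}$ of genus at most $1$, and take $(A_0,B_0)$ as in Lemma~\ref{lem:minimal}(a). The diagonal belongs to $\calZ$, so $B_0=A_0$. Theorem~\ref{thm:ratio}(a) gives $\df(A_0)\le c(0)$. If $A\circ U=A\circ V$, then by Picard's theorem $(U,V)$ takes values in a member of $\calZ$, and so $A_0\circ U=A_0\circ V$. The reverse implication is clear.
\end{proof}

\section{The second function and the other components}\label{sec:other}

In this section we assume that $A$ has at most $c$ irregular points for a Euclidean signature $\nu$, and that $C_{A,B}$ has a component $Z$ with $r(Z)\le\rho$. For each $p$ with $\nu(p)<\infty$, put
\[
\sigma_p:=\gamma_p^{\nu(p)}.
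\]
Sums over $p$ below are restricted to these points. Let $s_p$ be the \emph{number} of points of $\Omega_A$ moved by $\sigma_p$, and let $\theta_p$ be the \emph{proportion} of points of $\Omega_B$ moved by $\sigma_p$. For $(u,v)\in Z$ we have $n\theta_p\le s_p+\delta_{\sigma_p}(u,v)$. So Lemma~\ref{lem:irregular}(a) and \eqref{eq:budget} give
\begin{equation}\label{eq:supports}
\sum_ps_p\le6c\qquad\text{and}\qquad\sum_pn\theta_p\le c_1:=6c+R.
\end{equation}

\subsection{The largest Euclidean left factor}

Let $G_0$ be the normal subgroup of $G$ generated by the $\sigma_p$. Its orbits on $\Omega_A$ form a system of blocks, and so they define a decomposition
\[
A=E\circ T.
\]
A left factor of $A$ is $\nu$-Euclidean exactly when every $\sigma_p$ acts trivially on its generic fiber, that is, when $G_0$ does. Hence $E$ is $\nu$-Euclidean, and $k(T(x))$ is the largest field between $k(A(x))$ and $k(x)$ that corresponds to a $\nu$-Euclidean left factor. In particular, this field depends only on $A$ and $\nu$.

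The next result shows that $E$ accounts for almost all of the reducibility of $C_{A,B}$.

\begin{prop}\label{prop:pullback}
With at most $6cc_1$ exceptions, every component of $C_{A,B}$ is the full preimage of a component of $C_{E,B}$ under the map $(x,y)\mapsto(T(x),y)$.
\end{prop}

\begin{proof}
Let $H$ be the stabilizer of a point $v_0\in\Omega_B$. We must show that at most $6cc_1$ orbits of $H$ on $\Omega_A$ fail to be $G_0$-invariant.

Consider a pair $(p,u)$ such that $\sigma_p$ moves $u\in\Omega_A$. By \eqref{eq:supports} there are at most $6c$ such pairs. Let $\Gamma_{p,u}$ be the graph on $\Omega_A$ with edges $\{gu,g\sigma_pu\}$ for $g\in G$, and let $D$ be its degree. If $\sigma_p$ fixes $g^{-1}v_0$, then $g\sigma_pg^{-1}\in H$, so $gu$ and $g\sigma_pu$ lie in the same $H$-orbit. Therefore at most a proportion $\theta_p$ of the $nD/2$ edges join different $H$-orbits.

If any edge leaves a given $H$-orbit, then at least $D$ edges do, by Theorem~\ref{thm:mader} applied to a connected component of $\Gamma_{p,u}$. An edge leaves at most two orbits. So at most $n\theta_p\le c_1$ orbits have an edge of $\Gamma_{p,u}$ leaving them.

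An orbit that is left by no edge of any $\Gamma_{p,u}$ is invariant under all conjugates of all $\sigma_p$, and hence under $G_0$.
\end{proof}

\subsection{Components of genus at most one}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:minimal}(a) to $\calZ=\{Z\}$, and replace $(A,B)$ by $(A_0,B_0)$. Since $r(Z)\le0$, Theorem~\ref{thm:ratio}(a) gives a signature $\nu$ for which $A$ has at most $c:=c(0)$ irregular points. This is the first assertion. We keep the notation above, with $\rho=0$, and assume that
\[
b:=d_y(Z)>\max\{30c,2c_1\}.
\]
The constant in the theorem will be $\max\{30c,24c_1+6\}$.

We first show that there are at most four points $y$ for which $\nu(B(y))$ is finite and does not divide $l:=\deg_yB$. Given such a point, put $p=B(y)$, and choose $v\in\Omega_B$ in the cycle of $\gamma_p$ corresponding to $y$. The points of the normalization of $Z$ above $y$ correspond to the cycles of $\gamma_p^l$ on the $b$-element set $\{u:(u,v)\in Z\}$. By Lemma~\ref{lem:irregular}(a), all but at most $6c$ points of $\Omega_A$ lie in $\gamma_p$-cycles of length $\nu(p)$, and these points are moved by $\gamma_p^l$. So $y$ contributes at least $(b-6c)/2>2b/5$ to the ramification of $Z$ over the $y$-line. The total ramification is $2g(Z)-2+2b\le2b$, and the claim follows.

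If $A$ is $\nu$-Euclidean, this proves (a). Otherwise $s_p\ge2$ for some $p$. Let $(u,v)\in Z$. Given $gv$, the point $gu$ is uniformly distributed on a set of $b$ elements. So the probability that $\sigma_p$ moves both $gu$ and $gv$ is at most $\theta_ps_p/b$. Using \eqref{eq:supports}, we get
\[
\epsilon_{\sigma_p}(v,u)\ge\frac{s_p}n-\frac{\theta_ps_p}b\ge\frac{s_p}n\left(1-\frac{c_1}b\right)\ge\frac1n.
\]
On the other hand, $\epsilon_{\sigma_p}(v,u)\le24/m$ by \eqref{eq:onesided}. Thus $m\le24n$.

It remains to count the irregular points of $B$. Consider those irregular $y$ with $\nu(B(y))<\infty$. The local degrees which do not divide $\nu(B(y))$ add up to $\sum_pm\theta_p\le24c_1$. At the other such points the local degree is a proper divisor of $\nu(B(y))$, and we have shown that there are at most four of them. By Lemma~\ref{lem:irregular}(a), applied to $B$, there are at most $24c_1+6$ irregular points in all. This proves (b).
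\end{proof}

\section{Points of bounded degree}\label{sec:arith}

In this section $K$ is a number field and $k=\Kbar$. We call a quantity {\bf bounded} if it has an upper bound depending only on $d$.

\begin{prop}\label{prop:euclidean}
Let $\nu$ be a Euclidean signature invariant under $\Gal(\Kbar/K)$. Let $E\in K(z)$ be $\nu$-Euclidean, and let $B\in K(z)$ be nonconstant. Then only a bounded number of components of $C_{E,B}$ are defined over extensions of $K$ of absolute degree at most $d$.
\end{prop}

\begin{proof}
We may assume $[K:\bbQ]\le d$. We will enlarge $K$ several times by extensions of bounded degree; the components being counted remain defined over fields of bounded degree. We may thus assume that the points with $\nu(p)>1$ are $K$-rational and, after a change of coordinate, different from $\infty$.

Let $e\le6$ be the least common multiple of the finite values of $\nu$. Let $C\to\bbP^1$ be the cyclic cover given by
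\[
w^e=\prod_{1<\nu(p)<\infty}(t-p)^{e/\nu(p)}.
\]
It is geometrically irreducible, and its ramification index above $p$ is $\nu(p)$ whenever $\nu(p)<\infty$. If $\nu$ is finite everywhere, then $C$ has genus $1$. Otherwise $C$ has genus $0$, and exactly two of its points lie above the locus $\nu=\infty$. In that case we enlarge $K$ and identify $C$ with $\bbP^1$ so that these points are $0$ and $\infty$.

Pull back the covers $E$ and $B$ to $C$ and normalize. Each pullback has at most six components, and we enlarge $K$ so that all of them are defined over $K$. A component $V$ of $C_{E,B}$ also has at most six components after pullback to $C$. If $V$ is defined over a field of bounded degree, then so are these. Each of them is a component of some $D\times_CD'$, where $D$ and $D'$ are components of the pullbacks of $E$ and $B$. So it suffices to fix $D$ and $D'$ and to bound the number of components of $D\times_CD'$ defined over fields of bounded degree.

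Since $E$ is $\nu$-Euclidean, Abhyankar's lemma shows that $D\to C$ is unramified away from the locus $\nu=\infty$. If $C$ has genus $1$, then $D\to C$ is the quotient by translations by a finite Galois-stable subgroup $\Lambda$ of the elliptic curve $J:=\Jac(D)$. If $C$ has genus $0$, then $D\to C$ has the form $z\mapsto az^l$ over $K$, and it is the quotient by the subgroup $\Lambda=\mu_l$ of $J:=\bbG_m$.

In both cases $\Lambda$ acts transitively on the components of $D\times_CD'$, compatibly with $\Gal(\Kbar/K)$. As $\Lambda$ is abelian, all components have the same stabilizer $\Lambda_0$, which is Galois-stable. The components therefore form a torsor under $\Lambda/\Lambda_0$. This is a finite subgroup of $J/\Lambda_0$, which is either $\bbG_m$ or an elliptic curve over $K$.

Two components defined over fields of bounded degree differ by a torsion point of $J/\Lambda_0$ of bounded degree. Such a point has bounded order, by Theorem~\ref{thm:merel} or by the irreducibility of the cyclotomic polynomials. There are only boundedly many points of bounded order on $J/\Lambda_0$.
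\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $\calZ$ be the set of components containing infinitely many points of $S$. It is nonempty and Galois-stable, and its members contain all but finitely many points of $S$.

Let $Z\in\calZ$. Some $P\in S$ lies on $Z$ and on no other component. Then $Z$ is defined over $K(P)$, a field of absolute degree at most $d$. By Theorem~\ref{thm:frey}, there is a nonconstant $h\in k(Z)$ of degree at most $2d$. Since $k(Z)=k(x,y)$, the primitive element theorem gives $\lambda\in k$ such that $x+\lambda y$ is nonconstant and $k(Z)=k(h,x+\lambda y)$. The function $x+\lambda y$ has degree at most $2d_x(Z)$. Theorem~\ref{thm:CS} now gives $g(Z)\le4d\cdot d_x(Z)$, and hence $r(Z)\le8d$.

Choose $\varphi,A_0,B_0\in K(z)$ as in Lemma~\ref{lem:minimal}(a). By Theorem~\ref{thm:ratio}(a), there is a signature $\nu$ for which $A_0$ has at most $c:=c(8d)$ irregular points. This proves (a).

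For (b), if $\deg A_0\le12c$, then $C_{A_0,B_0}$ has at most $12c$ components and we are done. Otherwise $\nu$ is Galois-invariant, by Lemma~\ref{lem:irregular}(b). Write $A_0=E\circ T$ as in Section~\ref{sec:other}. The field $k(T(x))$ is determined by $A_0$ and $\nu$, so it is Galois-stable. By descent and L\"uroth's theorem we may take $E,T\in K(z)$.

By Proposition~\ref{prop:pullback}, all but a bounded number of members of $\calZ$ are full preimages of components of $C_{E,B_0}$. These components are distinct, and each is defined over an extension of $K$ of absolute degree at most $d$. Their number is bounded by Proposition~\ref{prop:euclidean}.
\end{proof}

\begin{rem}\label{rem:merel}
Theorem~\ref{thm:uniform}(b) implies Theorem~\ref{thm:merel}. Let $J$ be an elliptic curve over $K$ with rational torsion subgroup $\Lambda$, and let $A$ be the map induced on $x$-coordinates by $J\to J/\Lambda$. For each $Q\in\Lambda$, the points $(x(P),x(P+Q))$ with $P\in J$ form a component of $C_{A,A}$. This component determines $Q$ up to sign, and it has infinitely many points of degree at most $2$ over $K$. Hence $|\Lambda|\le2N(2[K:\bbQ])$.
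\end{rem}

Our constants are far from optimal, which leaves the following question.

\begin{ques}
For $A,B\in\bbQ(z)$, what is the largest possible number of components of $C_{A,B}$ with infinitely many rational points?
\end{ques}

\begin{thebibliography}{99}

\bibitem{AZ} R. M. Avanzi and U. M. Zannier, \emph{The equation $f(X)=f(Y)$ in rational functions $X=X(t)$, $Y=Y(t)$}, Compositio Math. \textbf{139} (2003), 263--295.

\bibitem{BKN} A. Behajaina, J. K\"onig, and D. Neftin, \emph{The Davenport--Lewis--Schinzel problem on the reducibility of $f(X)-g(Y)$}, arXiv:2603.27728.

\bibitem{BT} Yu. F. Bilu and R. F. Tichy, \emph{The Diophantine equation $f(x)=g(y)$}, Acta Arith. \textbf{95} (2000), 261--288.

\bibitem{DM} M. DeVos and B. Mohar, \emph{Small separations in vertex transitive graphs}, Electron. Notes Discrete Math. \textbf{24} (2006), 165--172; full version, arXiv:1110.4885.

\bibitem{faltings} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. (2) \textbf{133} (1991), 549--576.

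\bibitem{frey} G. Frey, \emph{Curves with infinitely many points of fixed degree}, Israel J. Math. \textbf{85} (1994), 79--83.

\bibitem{fried} M. Fried, \emph{On a theorem of Ritt and related Diophantine problems}, J. Reine Angew. Math. \textbf{264} (1973), 40--55.

\bibitem{GR} C. Godsil and G. Royle, \emph{Algebraic graph theory}, Graduate Texts in Mathematics, vol. 207, Springer, 2001.

\bibitem{GT} R. M. Guralnick and J. G. Thompson, \emph{Finite groups of genus zero}, J. Algebra \textbf{131} (1990), 303--341.

\bibitem{mader} W. Mader, \emph{Minimale $n$-fach kantenzusammenh\"angende Graphen}, Math. Ann. \textbf{191} (1971), 21--28.

\bibitem{merel} L. Merel, \emph{Bornes pour la torsion des courbes elliptiques sur les corps de nombres}, Invent. Math. \textbf{124} (1996), 437--449.

\bibitem{NZ} D. Neftin and M. E. Zieve, \emph{Monodromy groups of indecomposable coverings of bounded genus}, arXiv:2403.17167.

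\bibitem{pak18} F. Pakovich, \emph{On algebraic curves $A(x)-B(y)=0$ of genus zero}, Math. Z. \textbf{288} (2018), 299--310.

\bibitem{pak23} F. Pakovich, \emph{Tame rational functions: decompositions of iterates and orbit intersections}, J. Eur. Math. Soc. \textbf{25} (2023), 3953--3978.

\bibitem{pakLB} F. Pakovich, \emph{Lower bounds for genera of fiber products}, Israel J. Math.

\bibitem{ritt} J. F. Ritt, \emph{Prime and composite polynomials}, Trans. Amer. Math. Soc. \textbf{23} (1922), 51--66.

\bibitem{stich} H. Stichtenoth, \emph{Algebraic function fields and codes}, second ed., Graduate Texts in Mathematics, vol. 254, Springer, 2009.

\end{thebibliography}

\end{document}
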